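\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\operatorname{st}}

\title[Progressions with prescribed gap length]{Arithmetic progressions with prescribed gap length: a characterization of the admissible norms}
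\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{05D10, 11B30, 28A75, 52A21}
\keywords{Euclidean density theorem, arithmetic progression, convex body, Gowers norm, nilmanifold}

\begin{abstract}
For all $d,k\ge2$ we determine the norms on $\R^d$ for which every measurable set of positive upper Banach density contains $k$-term arithmetic progressions with gaps of all sufficiently large lengths. They are exactly the norms whose unit sphere cannot be covered by finitely many level sets of homogeneous polynomials of degree less than $k$. Neither smoothness nor curvature is assumed. The case $k=3$ answers a question of Cook, Magyar, and Pramanik. The main analytic step shows that Gowers norms control progressions whose gap is distributed according to any measure with absolutely continuous autocorrelation.
\end{abstract}

\maketitle
\tableofcontents

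\section{Introduction}

Fix integers $d,k\ge2$ and a norm $\|\cdot\|$ on $\R^d$ with unit sphere $\Sigma$. The upper Banach density of a measurable set $A\subseteq\R^d$ is
\[
\overline\delta(A):=\limsup_{N\to\infty}\sup_{x\in\R^d}N^{-d}\,\bigl|A\cap(x+[0,N]^d)\bigr|.
\]
Call the norm \emph{$k$-admissible} if for every measurable $A$ with $\overline\delta(A)>0$ there is a $\lambda_0$ such that, for each $\lambda\ge\lambda_0$, some $x,s\in\R^d$ satisfy
\begin{equation}\label{eq:AP}
x,\ x+s,\ \dots,\ x+(k-1)s\in A,\qquad \|s\|=\lambda .
\end{equation}
The Euclidean norm is $2$-admissible but not $3$-admissible, so the geometry of $\Sigma$ matters. We ask: \textit{which norms are $k$-admissible?} Our main result is the answer.

\begin{theorem}\label{thm:main}
Let $d,k\ge2$. A norm on $\R^d$ is $k$-admissible if and only if its unit sphere is not contained in a finite union of sets of the form
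\begin{equation}\label{eq:level}
\{s\in\R^d: P(s)=1\},\qquad P \text{ a real homogeneous polynomial},\quad 1\le\deg P\le k-1 .
\end{equation}
\end{theorem}

\begin{remark}
For $k=3$ the sets \eqref{eq:level} are hyperplanes and quadrics centered at the origin. A flat or circular piece of $\Sigma$ is not an obstruction by itself. For example, the planar norms whose unit balls are the intersection, or the convex hull, of two distinct overlapping congruent discs are $k$-admissible for every $k$. The $\ell^p$ norm is $k$-admissible exactly when $p\notin\{1,\dots,k-1,\infty\}$. The theorem is qualitative and gives no bound on $\lambda_0$.
\end{remark}

\subsection{Earlier work}

\textit{Two points.} The $2$-admissibility of the Euclidean norm is due to Furstenberg, Katznelson, and Weiss \cite{FKW}, Falconer and Marstrand \cite{FM}, and Bourgain \cite{Bo}. Kolountzakis \cite{Ko} extended it to every norm whose unit ball is not a polytope. This is the case $k=2$ of \textbf{Theorem \ref{thm:main}}.

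\textit{Three points.} Bourgain \cite{Bo} noticed that the parallelogram law prevents the Euclidean norm from being $3$-admissible. Cook, Magyar, and Pramanik \cite{CMP} proved that the $\ell^p$ norm is $3$-admissible when $1<p<\infty$, $p\ne2$, and $d$ is large in terms of $p$. Durcik, Kova\v{c}, and Rimani\'c \cite{DKR} extended this to corners. In Remark (b) after their Theorem 2.1, Cook, Magyar, and Pramanik leave open the problem of finding the right statement for a general norm. \textbf{Theorem \ref{thm:main}} solves that problem.

\textit{Larger patterns.} For longer progressions and large $d$, Durcik and Kova\v{c} \cite{DK} found an interval of $\ell^p$ gap lengths, of controlled size, in every dense subset of the unit cube. Ziegler \cite{Zi} proved that every finite pattern occurs at all large scales if an arbitrarily small fixed error is allowed. Spherical patterns are the subject of the recent preprint \cite{Sph}.

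\subsection{Gowers norms and singular measures}

For a probability measure $\sigma$ on $\T^d$ and bounded Borel functions $f_j$, put
\[
\Lambda_\sigma(f_0,\dots,f_{k-1}):=\iint\prod_{j=0}^{k-1}f_j(x+js)\,d\sigma(s)\,dx .
\]
Let $\widetilde\sigma$ be the reflection of $\sigma$, let $\Delta_hf(x):=f(x+h)\overline{f(x)}$, and let
\[
\|f\|_{U^t}^{2^t}:=\int\Delta_{h_1}\cdots\Delta_{h_t}f(x)\,dx\,dh_1\cdots dh_t .
\]

\begin{theorem}\label{thm:control}
Suppose that $\sigma*\widetilde\sigma$ is absolutely continuous. For every $k\ge2$ and $\eps>0$ there are $t\in\N$ and $\eta>0$ such that
\[
\max_j\sup|f_j|\le1,\quad \min_j\|f_j\|_{U^t}\le\eta\quad\Longrightarrow\quad|\Lambda_\sigma(f_0,\dots,f_{k-1})|\le\eps .
\]
\end{theorem}

Such estimates are usually proved by repeated differencing in $s$, which needs many parallelepipeds in the support of $\sigma$. A short strictly convex arc does not contain even a parallelogram. We instead adapt the method of OpenAI's solution of Rokhlin's multiple mixing problem \cite{OAI}, which in turn uses Austin's sated extensions \cite{Au}. From \cite{OAI} we take the scheme of absorbing one axis of an array into the state, deriving two rectangle identities, and extracting unimodular functions that multiply exactly and move in finite blocks.

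That paper concerns a single mixing transformation, reduced to one of zero entropy, and its theorem does not apply here. We therefore prove each step in the form we need. Our finite blocks come from the compactness of convolution with $\sigma$, and a counting argument on a lattice of large rank takes the place of entropy.

\textbf{Theorem \ref{thm:control}} is proved in \textsc{Section \ref{sec:control}}. We choose measures on $\Sigma$ in \textsc{Section \ref{sec:geometry}} and test them against nilsequences in \textsc{Section \ref{sec:nil}}. \textbf{Theorem \ref{thm:main}} is proved in \textsc{Section \ref{sec:proof}}. Our conventions on ultraproducts are in \textsc{Appendix \ref{app:ultra}}.

\section{Control by Gowers norms}\label{sec:control}

Let $\sigma$ be as in \textbf{Theorem \ref{thm:control}} and let $\cI$ be a countably infinite set. We work on the Loeb ultrapower of $(\T^d\times(\T^d)^{\cI},dx\otimes\sigma^{\otimes\cI})$, with coordinates $x$ and $s_i$. We keep only the $\sigma$-algebra generated by internal functions of $x$ and finitely many $s_i$. Permutations of $\cI$ and the translations $x\mapsto x+s_i$ preserve the measure. For finitely supported $n\in\Z^{\cI}$ write $n\cdot s:=\sum_i n_is_i$, and let $e_i$ be the unit vectors. A bounded function of $x$ is \emph{uniform} if all its Gowers norms have standard part zero.

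\begin{definition}[Screens]
A \emph{screen} is a pair $(E,R)$, where $E\subset\cI$ and $R\subset\Z^E\setminus\{0\}$ are finite and nonempty. Its $\sigma$-algebra is generated by the functions
\begin{equation}\label{eq:screen}
u\bigl(x+n\cdot s,(s_l)_{l\notin E}\bigr),\qquad n\in R,
\end{equation}
with $u$ internal and depending on finitely many variables. The \emph{shape} of the screen is the pair $(E,R)$ up to relabeling of $E$. The screen has \emph{degree $r$} if $|E|=1$ and $|R|=r$. It is a \emph{lattice screen} if $E$ can be split into pairs $\{i,i'\}$ so that $R$ lies in the group generated by the vectors $e_i-e_{i'}$. In a family of screens the sets $E$ are always disjoint.
\end{definition}

\begin{proposition}[The initial case]\label{prop:base}
A uniform function is orthogonal to every bounded function measurable with respect to a family of lattice screens and screens of degree one.
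\end{proposition}

\begin{proposition}[Conditional independence]\label{prop:indep}
Let $r\ge1$. Let $\cU$ be generated by a family of screens in which each lattice shape and each shape of degree at most $r$ occurs infinitely often. Let $I$ be the set of indices used by the family, and assume that $N:=\cI\setminus I$ is infinite. If $i\in N$, $J\subset\Z$, and $|J|=r+2$, then any bounded internal functions
\[
g_a(x+as_i,s_{i_1},\dots,s_{i_\nu}),\qquad a\in J,
\]
with $i_1,\dots,i_\nu\in I$ distinct, are conditionally independent given $\cU$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:control}}

We show by induction on $r$ that a uniform $f$ has conditional expectation zero with respect to any family of lattice screens and screens of degree at most $r$. The case $r=1$ is \textbf{Proposition \ref{prop:base}}. By martingale convergence, the assertion for a family follows from the assertion for its finite subfamilies.

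To pass from $r$ to $r+1$, take a finite family and induct on the number of its screens of degree $r+1$. Let $(\{i\},R)$ be one of them, and let $u_a$, $a\in R$, be functions \eqref{eq:screen} belonging to it. Add lattice screens and screens of degree at most $r$ to the remaining screens so that they generate a $\sigma$-algebra $\cU$ as in \textbf{Proposition \ref{prop:indep}}. We can arrange that $i\in N$ and that all other indices occurring in the $u_a$ lie in $I$. By induction $\E(f\mid\cU)=0$, so $\E(f\prod_au_a\mid\cU)=0$. This completes the induction.

If \textbf{Theorem \ref{thm:control}} failed, an ultralimit of counterexamples would give $\Lambda_\sigma(f_0,\dots,f_{k-1})\ne0$ with some $f_j$ uniform. After the substitution $x\mapsto x-js$, this says that $f_j$ correlates with a screen of degree $k-1$, which is impossible. \qed

\subsection{Proof of Proposition \ref{prop:base}: the Cauchy--Schwarz argument}

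We have $\int|\int\Delta_{y_1}\cdots\Delta_{y_t}f\,dx|^2dy=\|f\|_{U^{t+1}}^{2^{t+1}}$. Hence, if $|f|\le1$ and $(y_1,\dots,y_t)$ has a fixed absolutely continuous law, then
\begin{equation}\label{eq:ac}
\E_y\Bigl|\int\Delta_{y_1}\cdots\Delta_{y_t}f\,dx\Bigr|\longrightarrow0\qquad\text{as }\|f\|_{U^{t+1}}\to0 .
\end{equation}

Consider the integral of $f(x)$ against a finite product of functions \eqref{eq:screen}. For each lattice screen $(E,R)$, the vector $D$ of differences $s_i-s_{i'}$ has a density. At the cost of an arbitrarily small error, truncate the density so that it is bounded. Write $(s_i)_{i\in E}$ as a Borel function of $D$ and an independent auxiliary variable. We may now regard $D$ as Haar distributed, and regard the densities as a function belonging to an additional screen of degree one.

For each $n\in R$ we have $n\cdot s=\sum_lc_lD_l$ with some $c_l\ne0$. Introduce a new Haar distributed variable $h$ and substitute $D_l\mapsto D_l+h$, $x\mapsto x-c_lh$. The function belonging to $n$ does not depend on $h$. For each screen $(\{i\},\{a\})$, substitute $x\mapsto x-as_i$. Its function then does not depend on $s_i$.

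Apply the Cauchy--Schwarz inequality once in each of these variables. All factors other than $f$ disappear. What remains is bounded by the left side of \eqref{eq:ac}, with independent $y_1,\dots,y_t$ of the forms $c_l(h-h')$ and $a(s_i-s_i')$. Their laws are absolutely continuous, so the integral vanishes when $f$ is uniform. \qed

\subsection{Proof of Proposition \ref{prop:indep}: arrays and characters}

The $\sigma$-algebra $\cU$ is invariant under permutations of $N$ and under $x\mapsto x+s_i$ for $i\in N$. In particular, we may assume $\min J=0$.

\subsubsection{Locality}

Let $Y$ be the countable array of all values $g_a(x+n\cdot s,s_{j_1},\dots,s_{j_\nu})$, where $a\in J$, $n$ is supported in $I$, and $j_1,\dots,j_\nu\in I$ are distinct. It takes values in a compact metrizable space. For finitely supported $p\in\Z^N$, the \emph{state} $Y_p$ is obtained from $Y$ by replacing $x$ with $x+p\cdot s$. Let $\PP_\omega$ be the regular conditional law of $(Y_p)_p$ given $\cU$.

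\begin{lemma}\label{lem:local}
For almost every $\omega$ the following hold under $\PP_\omega$.
\begin{enumerate}
\item[(a)] Let $i\in N$ and let $C$ be a finite, possibly empty, union of lines $p+\Z e_i$. Given the states on $C$, the families of states on any $r+1$ of the hyperplanes $\{p_i=a\}$ are independent. The conditional law of each family depends only on the states on the intersection of its hyperplane with $C$.
\item[(b)] For disjoint pairs $\{i,i'\}\subset N$, the states on the lattice generated by the vectors $e_i-e_{i'}$ are independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a bounded function of finitely many entries of states on $\{p_i=0\}$, and let $R\subset\Z\setminus\{0\}$ have $r$ elements. Let $\cG$ be generated by the states on $C\cap\{p_i=0\}$ and by those generators of $\cU$ that do not involve $s_i$.

Choose screens $(\{j_1\},R),(\{j_2\},R),\dots$ of the family whose indices do not occur in $F$. The substitution $s_{j_1}\mapsto s_i$, $s_{j_2}\mapsto s_{j_1}$, $s_{j_3}\mapsto s_{j_2},\dots$ preserves the joint law of functions not involving $s_i$. It fixes $F$ and carries $\cG$ to a $\sigma$-algebra $\cG'$. This $\cG'$ contains $\cU$, the screen $(\{i\},R)$, and all states on $C$. Thus $\cG\subseteq\cG'$ and $\|\E(F\mid\cG)\|_2=\|\E(F\mid\cG')\|_2$, so
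\[
\E(F\mid\cG')=\E(F\mid\cG).
\]
All states on $\{p_i\in R\}$ are measurable with respect to the screen $(\{i\},R)$. By translation invariance, this proves (a). The same substitution with lattice screens and $C=\varnothing$ shows that $Y_0$ is independent of any finite set of other states on the lattice. This proves (b).
\end{proof}

\subsubsection{Characters}

Fix a typical $\omega$. In this part all expectations refer to $\PP_\omega$. Let $H_p$ be the space of square-integrable functions of $Y_p$ with mean zero. A \emph{segment} is a set $z+Je_i$ with $i\in N$. A function $\ell\in H_p$ is \emph{active} on a segment through $p$ if its conditional expectation given the other states of the segment is nonzero.

\begin{lemma}\label{lem:char}
For each $p$ there is an orthonormal family in $H_p$ of functions of modulus one, called \emph{characters} and considered up to scalars, with the following properties.
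\begin{enumerate}
\item[(a)] If the states on a segment are not independent, then at each of its points some character is active on it.
\item[(b)] A character active on a segment has a unique \emph{partner} at each other point of the segment. The partners are characters, and the product of the character and its partners is constant.
\item[(c)] Let two segments in different directions pass through $p$, with $p'$ on the first and $p''$ on the second. Let a character $\ell$ at $p$ have the partner $\ell'$ at $p'$ on the first segment. Then $\ell$ is active on the second segment if and only if $\ell'$ is active on its translate by $p'-p$. In that case, passing to partners via $p'$ or via $p''$ gives the same character at $p'+p''-p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\ne p'$ lie on a segment and let $Z$ be the tuple of its other $r$ states. By \textbf{Lemma \ref{lem:local}}, the variables $Y_p,Y_{p'},Z$ are pairwise independent. Define contractions $K(z):H_p\to H_{p'}$ by
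\[
K(Z)\phi=\E(\phi\mid Y_{p'},Z).
\]
We call $Z$ the parameter of $K$. The adjoint $K(z)^*$ is the corresponding operator from $p'$ to $p$. For bounded $\zeta$, the operator $K[\zeta]:=\E\,\zeta(Z)K(Z)$ has the bounded kernel $\E(\zeta(Z)\mid Y_p,Y_{p'})$, so it is compact.

Let $\cM_p$ be the set of all operators $K[\widetilde\zeta]^*K[\zeta]$, over all segments through $p$ and all choices of $p',\zeta,\widetilde\zeta$. It is stable under adjoints and complex conjugation.

\textit{Step 1: rectangle identities.} Consider a square array $z+Je_i+Je_{i'}$ with entries $Y_{ab}$, $a,b\in J$. Fix rows $a\ne a'$ and columns $b\ne b'$. Let $\cR$ consist of the other $r$ rows and $\cC$ of the other $r$ columns. We have operators
\[
A:H_{ab}\to H_{a'b},\quad A':H_{ab'}\to H_{a'b'},\quad B:H_{ab}\to H_{ab'},\quad B':H_{a'b}\to H_{a'b'},
\]
the first two with parameters in $\cR$ and the last two with parameters in $\cC$. For $\phi\in H_{ab}$ and $\psi\in H_{a'b}$, \textbf{Lemma \ref{lem:local}} gives
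\[
\E(\phi\mid\cR,\cC,\text{row }a')=A\phi,\qquad \E(\psi\mid\cR,\cC,\text{column }b')=B'\psi .
\]
Hence $\E(\phi\mid\cR,\cC,Y_{a'b'})=B'A\phi$. Exchanging rows and columns shows that this also equals $A'B\phi$. The same lemma shows that $Y_{a'b'}$ is independent of $(\cR,\cC)$. This proves the first of the almost sure identities
\begin{equation}\label{eq:rect}
B'A=A'B,\qquad BA^*=A'^*B' .
\end{equation}
The second follows by exchanging $a$ and $a'$.

\textit{Step 2: $\cM_p$ is commutative.} By \textbf{Lemma \ref{lem:local}}, $\cR$ and $\cC$ are independent given their common block. Take copies $\widetilde\cR,\widetilde\cC$ such that all four are independent given that block, and mark the resulting operators with tildes. Then \eqref{eq:rect} holds for each choice of a copy of $\cR$ and a copy of $\cC$. Therefore
\begin{equation}\label{eq:inter}
B\widetilde A^*A=\widetilde A'^*A'B,\qquad \widetilde A^*A\widetilde B^*=\widetilde B^*\widetilde A'^*A' ,
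\end{equation}
and so $\widetilde B^*B$ commutes with $\widetilde A^*A$. Each single parameter is independent of the common block, so parameters taken from different members of $\cR,\widetilde\cR,\cC,\widetilde\cC$ are independent. Integrating against test functions, we find that elements of $\cM_p$ from different directions commute.

To treat equal directions, we may take $p=0$. Fix the positions of $p,p'$ within $J$, and take $\zeta,\widetilde\zeta$ from a countable dense set of continuous functions. This gives one operator on $H_0$ for each direction $i\in N$. Their matrix entries against a countable dense set of continuous functions form an exchangeable sequence as functions of $\omega$. By de Finetti's theorem, each term of such a sequence is almost surely a limit of other terms. Hence:
\begin{equation}\label{eq:limit}
\parbox{0.8\textwidth}{each element of $\cM_p$ from a given direction is a weak limit of elements of $\cM_p$ from other directions.}
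\end{equation}
So all elements of $\cM_p$ commute. They are compact and normal, so $H_p$ has an orthonormal basis of joint eigenvectors. We define the characters to be the unit joint eigenvectors that are active on some segment. Then (a) holds, because any $r+1$ states of a segment are independent.

\textit{Step 3: partners.} Let the character $\ell_p$ be active on a segment, and let $K$ map from $p$ to another point $p'$ of it. We have
\[
K[\zeta_1]K[\zeta_2]^*\bigl(K[\zeta_3]\ell_p\bigr)=\langle K[\zeta_3]\ell_p,K[\zeta_2]\ell_p\rangle\,K[\zeta_1]\ell_p .
\]
The operators $K[\zeta_1]K[\zeta_2]^*$ lie in $\cM_{p'}$ and commute. Thus the nonzero space of all vectors $K[\zeta]\ell_p$ has dimension one, and
\[
K(z)\ell_p=\alpha(z)\overline{\ell_{p'}}
\]
for a unit vector $\ell_{p'}$ and a scalar function $\alpha\not\equiv0$. Moreover $K(z)^*\overline{\ell_{p'}}$ is a multiple of $\ell_p$.

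Apply the first identity in \eqref{eq:inter} to $\ell_p$, with $B=K$, and use the independence of the parameters. It shows that $\ell_{p'}$ is an eigenvector of all elements of $\cM_{p'}$ from other directions, hence of all of $\cM_{p'}$ by \eqref{eq:limit}. So $\ell_{p'}$ is a character. It also shows that if $\ell_p$ is active on a segment in another direction, then $\ell_{p'}$ is active on its translate. The converse follows by symmetry. In that case $B'A\ell_p=A'B\ell_p$ is nonzero with positive probability, and (c) follows.

The conditional expectation of $\ell_p$ given the other states is a function of $r+1$ independent variables, and it has the factor $\overline{\ell_{p'}}$ in the variable $Y_{p'}$ for each $p'$. Hence
\begin{equation}\label{eq:match}
\E(\ell_p\mid\text{the other states of the segment})=c\prod_{p'\ne p}\overline{\ell_{p'}},\qquad c=\E\Bigl(\ell_p\prod_{p'\ne p}\ell_{p'}\Bigr),\quad 0<|c|\le1 .
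\end{equation}
It follows that for $p'\ne p$,
\begin{equation}\label{eq:match2}
\E\Bigl(\prod_{p''\ne p'}\ell_{p''}\Bigm|Y_{p'}\Bigr)=c\,\overline{\ell_{p'}} .
\end{equation}
By \eqref{eq:match2}, applying the construction to any other member of the family $(\ell_{p'})$ returns the same family up to scalars. So \eqref{eq:match} and \eqref{eq:match2} hold at every point of the segment. Call $|c|$ the strength of the family.

\textit{Step 4: the strength is one.} By \eqref{eq:limit}, $\ell_p$ is also active in a second direction. By (c) we obtain a square array $(\ell_{ab})$ whose rows and columns are families of partners. Let $\rho_a$ and $\gamma_b$ be their strengths, and put
\[
Q:=\E\Bigl(\prod_{b'\ne b}\ell_{ab'}\prod_{a'\ne a}\overline{\ell_{a'b}}\Bigr).
\]
Row $a$ and column $b$ are independent given $Y_{ab}$, so \eqref{eq:match2} gives $|Q|=\rho_a\gamma_b$.

Now condition instead on the columns other than $b$. The rows other than $a$ are conditionally independent. By \eqref{eq:match}, the second product in $Q$ becomes $\prod_{a'\ne a}\rho_{a'}\prod_{b'\ne b}\ell_{a'b'}$, up to a unimodular constant. Since the columns other than $b$ are independent, we get
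\[
\rho_a\gamma_b=\prod_{a'\ne a}\rho_{a'}\prod_{b'\ne b}\gamma_{b'} .
\]
Choose $a,b$ to maximize the left side. Then $\rho_a\gamma_b\le(\rho_a\gamma_b)^{r+1}$. Hence $\rho_a\gamma_b=1$, and all strengths equal one.

Thus $\ell_p=c\prod_{p'\ne p}\overline{\ell_{p'}}$ at every point of the segment. The functions $|\ell_p|^2$ are therefore all equal, and since they are pairwise independent they are constant. So characters have modulus one, and (b) follows.

Finally, every nonzero vector in the joint eigenspace of a character is active, so it has constant modulus. If $\ell,\ell'$ lie in this eigenspace, then $\ell\overline{\ell'}$ is constant by polarization. So the eigenspace is a line, and distinct characters are orthogonal.
\end{proof}

\subsubsection{Finite blocks of characters}

Assume that \textbf{Proposition \ref{prop:indep}} fails. Then with positive probability some character at $0$ is active on $Je_i$.

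The characters at $0$, up to scalars, form a countable set defined by Borel conditions on $\PP_\omega$. By the Lusin--Novikov theorem they have a measurable enumeration $\ell_1,\ell_2,\dots$, possibly finite or empty. We can make it invariant under permutations of $N$. To do so, fix a dense sequence of continuous functions $\phi_m$. Order the characters by the least $n$ with $\max_{m\le n}|\langle\ell,\phi_m\rangle|>1/n$, and break the finite ties lexicographically using the sequence $(|\langle\ell,\phi_m\rangle|)_m$. Enumerate the characters at other points by translation.

By the Hewitt--Savage law, the enumeration at $0$ depends only on $x$ and $(s_l)_{l\in I}$. The partner relations on the line $\Z e_i$ depend in addition only on $s_i$. Fix a typical $(s_l)_{l\in I}$ for which the failure still has positive probability.

Let $X$ and $S$ be the Loeb spaces of $x$ and of $s_i$. Let $\widetilde X\subseteq X\times\N$ be the set of pairs $(x,t)$ for which $\ell_t$ exists, with the product $|\cdot|$ of Loeb measure and counting measure. For $a,b\in J$ define a partial map of $\widetilde X$ by
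\[
\theta_s^{ab}(x,t):=(x+(b-a)s,t')
\]
if, when $s_i=s$, the character $\ell_t$ is active on $(J-a)e_i$ and its partner at $(b-a)e_i$ has index $t'$. Here $\theta_s^{aa}$ is the identity on its domain. Each $\theta_s^{ab}$ is a measure preserving bijection from its domain to its range, with inverse $\theta_s^{ba}$. By \textbf{Lemma \ref{lem:char}}(c), for almost every $(s,s')$ we have
\begin{equation}\label{eq:commute}
\theta_s^{ab}\theta_{s'}^{a'b'}=\theta_{s'}^{a'b'}\theta_s^{ab}
\end{equation}
as partial maps, modulo null sets.

\begin{lemma}\label{lem:blocks}
There is a set $C\subseteq\widetilde X$ with $0<|C|<\infty$ and the following property. Let $L\in\N$ and $\eta>0$. There are a set $S_0\subseteq S$ of positive measure and sets $C_\alpha\subseteq\widetilde X$, indexed by multisets $\alpha$ of at most $L$ elements of $J\setminus\{0\}$, with $C_\varnothing=C$ and $|C_\alpha|\le|C|$. For $s\in S_0$, $|\alpha|<L$, and $b\in J\setminus\{0\}$, the map $\theta_s^{0b}$ sends all of $C_\alpha$, except for a set of measure at most $\eta$, into $C_{\alpha+b}$. Here $\alpha+b$ is $\alpha$ with one more copy of $b$.
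\end{lemma}

\begin{proof}
A function composed with a partial map is taken to be zero off the domain. Fix $b_0\in J\setminus\{0\}$ and define a contraction of $L^2(\widetilde X)$ by
\[
\Theta w(x,t):=\int_S w\bigl(\theta_s^{0b_0}(x,t)\bigr)\,d\sigma(s).
\]
It is a countable matrix of positive operators on $L^2(X)$, each dominated by $w\mapsto\int w(\cdot+b_0s)\,d\sigma(s)$. By the Riemann--Lebesgue lemma applied to $\sigma*\widetilde\sigma$, this convolution is a norm limit of finite rank operators. The Dodds--Fremlin theorem \cite{DF} states that a positive operator on an $L^2$ space dominated by a compact operator is compact. Hence $\Theta$ has separable range.

Let $w$ be the indicator of $\{t\le T\}$ and let $v:=\Theta w$. For large $T$ and small $\tau>0$, the set $V:=\{v>\tau\}$ has finite positive measure, and $\int|\theta_s^{00}V|\,d\sigma(s)\ge\int_Vv>0$. By \eqref{eq:commute},
\[
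v\circ\theta_s^{b0}=\Theta(w\circ\theta_s^{b0})
\]
for almost every $s$ and all $b\in J$. So the sets $\theta_s^{0b}V=\{v\circ\theta_s^{b0}>\tau\}$ lie in a fixed countably generated $\sigma$-algebra. The map $s\mapsto(\theta_s^{0b}V)_{b\in J}$ therefore takes values in a separable metric space, and it is measurable by Fubini's theorem. Choose $(C^b)_{b\in J}$ in the support of its law with $|C^0|>0$, and put $C:=C^0$. Since $\theta_s^{0b}\theta_s^{00}=\theta_s^{0b}$, for each $\delta>0$ there is a set $S_0$ of positive measure such that
\begin{equation}\label{eq:close}
|\theta_s^{0b}C\,\triangle\,C^b|\le\delta\qquad(s\in S_0,\ b\in J).
\end{equation}

Choose typical $u_1,\dots,u_L\in S_0$, and for $\alpha=\{b_1\le\dots\le b_m\}$ put $C_\alpha:=\theta_{u_1}^{0b_1}\cdots\theta_{u_m}^{0b_m}C$. By \eqref{eq:commute}, any letter of such a word can be moved next to $C$. By \eqref{eq:close}, replacing its subscript with a new typical point of $S_0$ then changes the set by measure at most $2\delta$. So two words with the same multiset of superscripts, each having typical subscripts, give sets that differ by measure at most $4L\delta$.

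For almost every $s\in S_0$ we conclude that $|\theta_s^{0b}C_\alpha\,\triangle\,C_{\alpha+b}|\le4L\delta$. In the same way $|C_\alpha\setminus\theta_s^{00}C_\alpha|\le\delta$. Take $\delta=\eta/(4L+1)$ and discard a null subset of $S_0$.
\end{proof}

\subsubsection{Counting}

Put $m:=r+3$ and label $2m$ elements of $N$ as $1,\dots,2m$. For large $M$ let
\[
G:=\Bigl\{\sum_{l=1}^m n_l(e_{2l-1}-e_{2l}):1\le n_l\le M\Bigr\},\qquad G':=\{M+1,\dots,M+\max J\}^{2m}.
\]
Apply \textbf{Lemma \ref{lem:blocks}} with $L:=2m(2M+1)$ and with $\eta$ small in terms of $M$. Choose $s_1,\dots,s_{2m}$ independently in $S_0$, and choose $x$ at random. Say that the $t$-th character at $p$ has \emph{class} $\alpha$ if $(x+p\cdot s,t)\in C_\alpha$. Let $\kappa>0$ be the measure of the projection of $C$ to $X$. Implicit constants below do not depend on $M$. Consider the following events.
\begin{enumerate}
\item At least $\kappa M^m/2$ points of $G$ carry a character of class $\varnothing$.
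\item The points of $G'$ carry $O(M^{r+1})$ characters that have a class.
\item At each $p\in[-M,M+\max J]^{2m}$, every character of class $\alpha$ with $|\alpha|<L$ is active on $p+Je_i$ for all $i\le2m$. Its partner at $p+be_i$ has class $\alpha+b$ for each $b\in J\setminus\{0\}$.
\end{enumerate}
Event (1) has probability at least $\kappa/2$. There are $O(M^{r+1})$ classes and $|G'|=O(1)$, so with a suitable constant (2) has probability at least $1-\kappa/8$. For small $\eta$ the same is true of (3). Fix a typical $\omega$ at which all three hold.

Start with a character of class $\varnothing$ at a point of $G$. Whenever a factor sits at a point $p$ with some $p_i\le M$, $i\le 2m$, use (3) and \textbf{Lemma \ref{lem:char}}(b) to express it through its $r+1$ partners on $p+Je_i$. After at most $L$ rounds all factors sit in $G'$. So the character is, up to a scalar, a product of at most $(r+1)^L$ of the characters in (2) and their inverses.

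Choose one character of class $\varnothing$ at each point counted in (1). Up to scalars, the number of different products of subsets of these is at most
\[
\bigl(2M^m(r+1)^L+1\bigr)^{O(M^{r+1})}=\exp O(M^{r+2}).
\]
On the other hand, the chosen characters are unimodular, have mean zero, and are independent by \textbf{Lemma \ref{lem:local}}(b). So the products over distinct subsets are orthogonal, and there are at least $2^{\kappa M^{r+3}/2}$ of them. This is a contradiction for large $M$, and \textbf{Proposition \ref{prop:indep}} follows. \qed

\section{Measures on the unit sphere}\label{sec:geometry}

In this section and the next, assume that $\Sigma$ is not contained in a finite union of sets \eqref{eq:level}. Put $u(s):=\log\|s\|$. A \emph{patch} is a piece of $\Sigma$ that is a Lipschitz graph over a closed cube. For a nonzero homogeneous polynomial vector field $V$, let
\[
\Sigma_V:=\{s\in\Sigma:\nabla u(s)\text{ exists and }V(s)\text{ is a multiple of it}\}.
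\]
The cone over a subset of $\Sigma$ of positive surface measure has positive volume. Hence a nonzero homogeneous polynomial vanishes only on a null subset of $\Sigma$.

\begin{proposition}[Choice of measures]\label{prop:measures}
There are probability measures $\sigma_1,\sigma_2,\dots$, each carried by a patch and absolutely continuous with respect to surface measure, that satisfy one of the conditions
\begin{enumerate}
\item[(A1)] for every nonzero homogeneous polynomial vector field $V$, we have $\sigma_a(\Sigma_V)=0$ for all large $a$;
\item[(A2)] all $\sigma_a$ are carried by one real-analytic patch that lies in no set \eqref{eq:level};
\end{enumerate}
and also one of the conditions
\begin{enumerate}
\item[(B1)] for each $a$, the law of the normal line under $\sigma_a$ has no atoms;
\item[(B2)] the $\sigma_a$ are uniform measures on cubes in pairwise non-parallel hyperplanes.
\end{enumerate}
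\end{proposition}

Put $\sigma^M:=M^{-1}\sum_{a\le M}\sigma_a$.

\begin{proposition}[Control of the averaged measures]\label{prop:averaged}
Let $\eps>0$, let $M$ be large in terms of $\eps,d,k$, and let $C>0$. Let $\mu$ be the image of $\sigma^M$ under $s\mapsto s/C\bmod\Z^d$. There are $t$ and $\eta>0$ such that $|\Lambda_\mu(f_0,\dots,f_{k-1})|\le\eps$ whenever $f_j:\T^d\to[-1,1]$ and $\min_j\|f_j\|_{U^t}\le\eta$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:measures}: rational normal fields}

\begin{lemma}[Finitely many pieces]\label{lem:finite}
Let $P_1,\dots,P_q$ be homogeneous polynomials of positive degrees, and suppose that the functions $v_b:=\log|P_b|/\deg P_b$ have distinct gradients. Suppose that $O\subseteq\R^d\setminus\{0\}$ is open and of full measure, and that near each point of $O$ we have $u=v_b+c$ for some $b$ and some constant $c$. Then only finitely many pairs $(b,c)$ occur.
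\end{lemma}

\begin{proof}
By homogeneity we may assume that $O$ is a cone. If the lemma fails, there are points $p_n\in O\cap\Sigma$, an index $a$, and distinct constants $c_n$ such that $u=v_a+c_n$ near $p_n$. We may assume $p_n\to p$.

By the {\L}ojasiewicz gradient inequality, $|\nabla v_b|\to\infty$ on approach to a zero of $P_b$, whereas $\nabla u$ is bounded near $p$. So only indices $b$ with $P_b(p)\ne0$ occur in a small ball around $p$. We discard the other indices. The functions
\[
\phi_{bb'}:=v_b-v_{b'}-(v_b-v_{b'})(p),\qquad b\ne b',
\]
are analytic and not identically zero on a small ball around $p$.

By Hironaka's theorem \cite[Section 4]{BM}, there is a proper analytic map $\pi$ from a $d$-dimensional manifold onto this ball such that, in suitable local coordinates, every $\phi_{bb'}\circ\pi$ is a monomial times a non-vanishing function. Lift the $p_n$, pass to a convergent subsequence, and center such coordinates at the limit. The monomials are non-constant because $\phi_{bb'}(p)=0$. After perturbing the lifts, changing signs, and passing to a further subsequence, we have points $y^n\to0$ with positive coordinates such that $u=v_a+c_n$ near $\pi(y^n)$.

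Take $n$ large, and then $n'$ with $y^{n'}\le y^n/2$ in every coordinate. Along the segment $y(t):=(1-t)y^n+ty^{n'}$ we have $\dot y_l/y_l\le-1/2$ for all $l$. Hence, with $\gamma:=\pi\circ y$,
\[
\frac{d}{dt}\log|\phi_{bb'}(\gamma(t))|\le-\frac12+O(|y^n|)<0 .
\]
So the continuous functions $(v_b\circ\gamma)'$ are strictly ordered on $[0,1]$. Translate $\gamma$ by a small generic vector. This preserves the ordering and the formulas for $u$ near the endpoints, and it ensures that $\gamma(t)\in O$ for almost every $t$.

Since the norm is convex, $(u\circ\gamma)'(t)+Ct$ is non-decreasing for some $C$. Almost everywhere, $(u\circ\gamma)'$ equals one of the functions $(v_b\circ\gamma)'$, so it can only switch from a smaller one to a larger one. It equals $(v_a\circ\gamma)'$ near both endpoints, and hence throughout. This gives $c_n=c_{n'}$, a contradiction.
\end{proof}

We now prove the proposition. If $\Sigma_V$ has positive measure, then almost everywhere on it $\nabla u$ equals the rational field $R_V:=V/(s\cdot V)$. Two such sets agree almost everywhere if their fields $R_V$ coincide, and are almost disjoint otherwise. So, modulo null sets, they form a countable disjoint family. There are three cases.

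\textit{The family does not cover almost all of $\Sigma$.} Let every $\sigma_a$ be normalized surface measure on one subset of the complement that has positive measure and lies in a patch. Then (A1) holds. Taking $V$ constant gives (B1).

\textit{The family is infinite.} Place the $\sigma_a$ on distinct members. Then (A1) holds. If the normal line has an atom on a member, that member is a pair of opposite facets. If infinitely many members are of this kind, we can arrange (B2). Otherwise we can arrange (B1).

\textit{The family is finite and covers almost all of $\Sigma$.} Then $\nabla u$ agrees almost everywhere on $\R^d$ with one of finitely many rational fields. At almost every point $s$, the function $u$ is differentiable and these fields are defined and distinct. By convexity of the norm, $\nabla u$ is continuous at $s$ relative to its domain. So only one of the fields occurs near $s$, and $u$ is analytic there. Thus on an open cone $O$ of full measure, $\nabla u$ is locally one of the fields.

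Suppose that every point of $O\cap\Sigma$ has a neighborhood in $\Sigma$ contained in a set \eqref{eq:level}. Then locally $u=\log|P|/\deg P$. Choosing one such $P$ for each field that occurs, we can apply \textbf{Lemma \ref{lem:finite}}. It shows that $O\cap\Sigma$, and hence its closure $\Sigma$, lies in finitely many sets \eqref{eq:level}. This contradicts our assumption.

So some analytic patch lies in no set \eqref{eq:level}. Let every $\sigma_a$ be normalized surface measure on it. Then (A2) holds, and so does (B1), because the patch is analytic and not flat. \qed

\subsection{Proof of Proposition \ref{prop:averaged}: curved and flat pieces}

Assume (B1). In the coordinates of the patch, the Lipschitz map $(s,s')\mapsto s-s'$ has surjective differential at $\sigma_a\otimes\sigma_a$-almost every point. By the coarea formula, $\sigma_a*\widetilde\sigma_a$ is absolutely continuous. Apply \textbf{Theorem \ref{thm:control}} to the image of each $\sigma_a$ with $a\le M$.

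Assume (B2). For a bounded convex set $Q$, define $\|f\|_{U^t_Q}$ like $\|f\|_{U^t}$, but with each $h_l$ the difference of two independent uniform points of $Q$. For a sum $Q+Q'$ use the convolution of the two uniform measures. Let $Q_a$ be the cube carrying $\sigma_a$, translated to the origin and scaled by $\theta/C$, where $\theta>0$ is small.

Fix $j$, and let $h_l$, $l\ne j$, be independent and uniform in $Q_a$. In the part of $\Lambda_\mu$ that comes from $\sigma_a$, substitute
\[
s\mapsto s+\sum_{l\ne j}\frac{h_l}{j-l},\qquad x\mapsto x-\sum_{l\ne j}\frac{l\,h_l}{j-l}.
\]
This costs an error $O_{d,k}(\theta)$. The factor $f_l$ now does not depend on $h_l$, and the argument of $f_j$ is $x+js+\sum_lh_l$. The Cauchy--Schwarz inequality gives
\[
|\Lambda_\mu(f_0,\dots,f_{k-1})|\le\E_{a\le M}\|f_j\|_{U^{k-1}_{Q_a}}+O_{d,k}(\theta).
\]
We use the Bessel inequality of Tao and Ziegler \cite[Theorem 1.23]{TZ}. For $|f|\le1$ it states that
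\[
\E_{a,b\le M}\|f\|_{U^{2t-1}_{\delta Q_a+\delta Q_b}}\le\delta\quad\Longrightarrow\quad\E_{a\le M}\|f\|_{U^t_{Q_a}}\le c(\delta),
\]
where $c(\delta)\to0$ as $\delta\to0$, and $c$ depends only on $t$ and the rank of the $Q_a$. It is stated there for generalized arithmetic progressions. We apply it with $t=k-1$ to grids in the cubes, and let the mesh tend to zero.

Choose $\delta$ with $c(\delta)\le\eps/2$, and take $M>4/\delta$. The terms with $a=b$ contribute less than $\delta/4$. For $a\ne b$ the measure on $\delta Q_a+\delta Q_b$ is absolutely continuous. By \eqref{eq:ac}, these terms are less than $\delta/4$ once $\|f_j\|_{U^{2k-2}}$ is small enough. Choosing $\theta$ small in terms of $\eps$ finishes the proof. \qed

\section{Equidistribution on nilmanifolds}\label{sec:nil}

Nilpotent Lie groups are connected and simply connected. A map into such a group is \emph{polynomial} if its logarithm is. Let $\beta$ be the uniform probability measure on $[-1,1]^d$.

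\begin{proposition}[Counting for nilsequences]\label{prop:nil}
Let $G/\Gamma$ be a standard nilmanifold, let $F\in C(G/\Gamma)$, and let $g$ be an internal polynomial map from $\R^d$ to $G$ of standard degree. For standard $\lambda>0$ put
\[
I(\sigma,\lambda):=\st\int_{[0,1]^d}\int\prod_{j=0}^{k-1}F\bigl(g(\lambda y+j\lambda s)\Gamma\bigr)\,d\sigma(s)\,dy .
\]
Then $\lim_{a\to\infty}\limsup_{\lambda\to\infty}|I(\sigma_a,\lambda)-I(\beta,\lambda)|=0$.
\end{proposition}

The proof combines a factorization in the manner of Green and Tao \cite{GT} with the familiar argument that limits of expanding curves are invariant under one-parameter subgroups. See Kra, Shah, and Sun \cite{KSS} for related results on dilated curves.

\subsection{A criterion for Lipschitz maps}

\begin{definition}[Oscillation]
Let $W\subset\R^n$ be a cube and let $\rho$ be a probability density on $W$. Lipschitz maps $h_\nu$ from $W$ to a nilpotent group \emph{oscillate on $\rho$} if there are $\kappa_\nu\to\infty$ such that $\kappa_\nu^{-1}(\partial_lh_\nu)h_\nu^{-1}$ converges in $L^\infty(W)$ to some $X_l$ for each $l\le n$, and $(X_1,\dots,X_n)\ne0$ almost everywhere on $\{\rho>0\}$.
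\end{definition}

\begin{lemma}\label{lem:equi}
Let $H/\Delta$ be a nilmanifold, $F\in C(H/\Delta)$, and $\eps>0$. There is a finite set $\cN$ of proper connected rational normal subgroups of $H$ with the following property. For any $W$ and $\rho$, if $h_\nu:W\to H$ are Lipschitz and their projections to $H/N$ oscillate on $\rho$ for every $N\in\cN$, then
\[
\limsup_{\nu\to\infty}\Bigl|\int_WF(h_\nu\Delta)\rho-\int_{H/\Delta}F\Bigr|\le\eps .
\]
\end{lemma}

\begin{proof}
We induct on $\dim H$, the trivial group being clear. By Fej\'er's theorem we may assume that $F$ transforms under the center $Z$ by a character $\chi$ trivial on $Z\cap\Delta$. If $\ker\chi$ has positive dimension, pass to the quotient by its identity component. Otherwise $\dim Z=1$, $\chi$ is nontrivial, and $\int F=0$.

Let $X\ne0$ lie in the Lie algebra. No nonzero function in $L^2(H/\Delta)$ with central character $\chi$ is invariant under $\exp(\R X)$. This is clear for central $X$. For other $X$, the Mautner phenomenon \cite{Mo} says that an invariant vector is fixed by the subgroup corresponding to the ideal generated by all brackets $[X,X']$, and that subgroup contains $Z$.

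By the mean ergodic theorem, the averages $F_{X,T}:=T^{-1}\int_0^TF(\exp(tX)\,\cdot\,)\,dt$ tend to zero in $L^2$. By compactness, there is a finite set of values of $T$ such that each unit vector $X$ has $\|F_{X,T}\|_2^2\le\eps^2/4$ for one of them. For these $T$ and unit $X$, the functions $|F_{X,T}|^2$ form a compact subset of $C(H/Z\Delta)$. Take a finite $\eps^2/4$-net in it and apply the induction hypothesis to each member, with error $\eps^2/4$. Let $\cN$ consist of the trivial subgroup and the preimages in $H$ of the subgroups so obtained.

Along a subsequence, the images of Lebesgue measure under $w\mapsto(w,h_\nu(w)\Delta)$ converge weakly to a measure $dw\,d\mu_w$. For smooth $\Psi$ and a test function $\phi$ on the interior of $W$, integration by parts gives
\[
\int\phi(w)\,\mu_w(X_l(w)\Psi)\,dw=\lim_\nu\kappa_\nu^{-1}\int\phi\,\partial_l[\Psi(h_\nu\Delta)]\,dw=0 .
\]
So for almost every $w\in\{\rho>0\}$, the measure $\mu_w$ is invariant under $\exp(\R X)$ for some unit vector $X$.

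The induction hypothesis applies to every density carried by $\{\rho>0\}$. Hence $|\mu_w(\Psi)-\int\Psi|\le\eps^2/4$ for almost every such $w$ and every $\Psi$ in the net. For a suitable $T$ we obtain
\[
|\mu_w(F)|^2=|\mu_w(F_{X,T})|^2\le\mu_w(|F_{X,T}|^2)\le\eps^2 .
\]
Integrating against $\rho$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nil}: factorization and leading terms}

Call a polynomial map into $G^k$ \emph{split} if it has the form $(y,s)\mapsto(g_j(y+js))_{0\le j<k}$. Split maps form a group that contains the constants. Call an internal polynomial \emph{negligible} if all its coefficients are infinitesimal.

Write $(g(y+js))_j=c\,h_0(y,s)\gamma$, where $c$ is bounded, $\gamma$ is an internal element of $\Gamma^k$, and $h_0(0)=1$. Choose a standard connected rational subgroup $H\le G^k$ of least dimension for which $h_0=\epsilon h$, where $\epsilon$ and $h$ are split maps of standard degree equal to $1$ at the origin, $\log\epsilon$ is negligible, and $h$ takes values in $H$.

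Let $\xi:H\to\R$ be a nonzero homomorphism that is integral on $\Delta:=H\cap\Gamma^k$. We claim that $\xi\circ h$ is not negligible. Composition with $\xi$ is a standard linear map on the finite-dimensional space of logarithms of $H$-valued split maps that equal $1$ at the origin and have degree at most $\deg h$. It has a standard linear right inverse on its range. So if $\xi\circ h$ were negligible, there would be such a split map $\epsilon'$ with negligible logarithm and $\xi\circ\epsilon'=\xi\circ h$. Then $\epsilon'^{-1}h$ would take values in $\ker\xi$, contradicting minimality.

Put $\Phi(z):=F^{\otimes k}(\st(c)z)$ for $z\in H/\Delta$. Then
\[
I(\sigma,\lambda)=\st\iint\Phi(h(\lambda y,\lambda s)\Delta)\,d\sigma(s)\,dy .
\]
Given $\eps>0$, take $\cN$ from \textbf{Lemma \ref{lem:equi}} for $\Phi$. For $N\in\cN$ choose $\xi_N$ as above that vanishes on $N$, and let $\omega_N$ be the projection of the polynomial $1$-form $(dh)h^{-1}$ to the Lie algebra of $H/N$. It is not negligible, since $d(\xi_N\circ h)$ is one of its components.

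Divide $\omega_N$ by the norm of its coefficients and take the standard part. Let $\omega_N^*\ne0$ be the homogeneous part of top degree of the result. Define $P_N\ne0$ from $\xi_N\circ h$ in the same way.

Let $\lambda_\nu\to\infty$, and let $\sigma$ be $\beta$ or some $\sigma_a$. For each $\nu$, choose a term of the sequence representing $h$ for which the integral above and the normalized coefficients are sufficiently close to their standard parts. Dilate its argument by $\lambda_\nu$. This gives standard polynomial maps $h_\nu$ of bounded degree with
\[
\iint\Phi(h_\nu\Delta)\,d\sigma\,dy=I(\sigma,\lambda_\nu)+o(1).
\]
After division by factors tending to infinity, the projections of $(dh_\nu)h_\nu^{-1}$ converge to $\omega_N^*$, and the polynomials $\xi_N\circ h_\nu$ converge to $P_N$. We check the hypothesis of \textbf{Lemma \ref{lem:equi}} along a subsequence. For $\sigma=\beta$ it holds because $\omega_N^*\ne0$ almost everywhere. For $\sigma=\sigma_a$, parametrize the product of $[0,1]^d$ and the patch by a cube $W$.

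\textit{Case (A1).} We need $\omega_N^*$ to be nonzero on the tangent space of $[0,1]^d\times\Sigma$ at $dy\,d\sigma_a$-almost every point. If $\omega_N^*$ has a nonzero $dy$-coefficient, this follows from the homogeneity of that coefficient. Otherwise, a nonzero scalar component of $\omega_N^*$ has the form $\sum_\alpha y^\alpha\,V_\alpha(s)\cdot ds$ with homogeneous fields $V_\alpha$. Choose $V_\alpha\ne0$. If $s\notin\Sigma_{V_\alpha}$, the component is nonzero on the tangent space at $s$ for almost every $y$. So the hypothesis holds for all large $a$, independently of $(\lambda_\nu)$.

\textit{Case (A2).} We first show that $P_N$ is not constant on $W$. Otherwise $\nabla_yP_N$ vanishes on a cone with interior points, so $P_N=P_N(s)$. Since $h$ is split, $\xi_N\circ h$ is a sum of polynomials in the variables $y+js$. For each $v\in\R^d$ it is therefore annihilated by
\[
\prod_{j=0}^{k-1}(v\cdot\nabla_s-j\,v\cdot\nabla_y),
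\]
and so is $P_N$. Hence $1\le\deg P_N\le k-1$. The constant value of $P_N$ on the patch is nonzero by homogeneity. So the patch lies in a set \eqref{eq:level}, contrary to (A2).

It follows that the pullbacks to $W$ of the projections of $(dh_\nu)h_\nu^{-1}$ have norms tending to infinity. They lie in a fixed finite-dimensional space of analytic forms. After normalization, a subsequence converges to a nonzero analytic form, and such a form is nonzero almost everywhere. So the hypothesis holds in this case too.

By \textbf{Lemma \ref{lem:equi}}, $\limsup_\lambda|I(\sigma,\lambda)-\int\Phi|\le\eps$ for $\sigma=\beta$ and for $\sigma=\sigma_a$ with $a$ large. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Proof of sufficiency: reduction to nilsequences}

Assume that $\Sigma$ is not covered by finitely many sets \eqref{eq:level}. Let $\overline\delta(A)>0$, and suppose that \eqref{eq:AP} has no solution for a sequence $\lambda=\lambda_i\to\infty$. We may assume that $A$ is Borel. Choose an internal cube $Q$ of infinite side in which $A$ has non-infinitesimal density, and give it the normalized Loeb measure. Finite translations preserve this measure. For bounded internal functions on $\R^d$ put
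\[
\Lambda_{\sigma,\lambda}(f_0,\dots,f_{k-1}):=\st\frac1{|Q|}\int_Q\int\prod_jf_j(x+j\lambda s)\,d\sigma(s)\,dx,
\]
and write $\Lambda_{\sigma,\lambda}(f)$ when all arguments equal $f$. If all $|f_j|\le1$, this is at most $\min_j\|f_j\|_{L^1(Q)}$ in absolute value.

Let $f:=1_A$. Then $\Lambda_{\sigma^M,\lambda_i}(f)=0$ for all $M$ and $i$. By Szemer\'edi's theorem \cite{Sz}, there are $n_0$ and $c'>0$ such that for each finite $s$ some $1\le n\le n_0$ has $|Q|^{-1}\int_Q\prod_jf(x+jns)\,dx\ge c'$. Integrating over $s\in[-\lambda/n_0,\lambda/n_0]^d$ gives
\begin{equation}\label{eq:lower}
\Lambda_{\beta,\lambda}(f)\ge c>0\qquad\text{for all standard }\lambda>0 .
\end{equation}

Call a bounded real internal function $\psi$ \emph{structured} if for almost every $x\in Q$ there are $G/\Gamma,F,g$ as in \textbf{Proposition \ref{prop:nil}} such that $\psi(x+y)-F(g(y)\Gamma)$ is infinitesimal for all finite $y$. The structured functions form an algebra that is closed under composition with continuous functions. So they are dense in the real $L^2$ space of the $\sigma$-algebra $\mathcal Z$ that they generate.

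Fix $\eps>0$. Choose a structured $\psi$ with values in $[0,1]$ and $\|\psi-\E(f\mid\mathcal Z)\|_1\le\eps$. Let $f^\perp$ be an internal representative of $f-\E(f\mid\mathcal Z)$ with $|f^\perp|\le1$. Let $M$ be large as in \textbf{Proposition \ref{prop:averaged}}, and let $\sigma\in\{\sigma^M,\beta\}$. We claim that
\begin{equation}\label{eq:unif}
\limsup_{\lambda\to\infty}|\Lambda_{\sigma,\lambda}(f_0,\dots,f_{k-1})|=O_{d,k}(\eps)
\end{equation}
if the $f_j$ take values in $[-1,1]$ and one of them is $f^\perp$.

Choose $C$ so large that $k\operatorname{supp}\sigma\subseteq[-C\eps,C\eps]^d$. Tile $Q$, up to a null set, by cubes of side $C\lambda$, and identify each of them with $\T^d$. Up to an error $O_d(\eps)$, the form $\Lambda_{\sigma,\lambda}$ is the mean over the cubes of $\Lambda_\mu$, where $\mu$ is the image of $\sigma$ under $s\mapsto s/C$. Apply \textbf{Proposition \ref{prop:averaged}} if $\sigma=\sigma^M$, and \textbf{Theorem \ref{thm:control}} if $\sigma=\beta$.

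If \eqref{eq:unif} fails, there are $t$ and $\eta>0$ such that, for arbitrarily large standard $\lambda$, the function $f^\perp$ has $U^t$ norm at least $\eta$ on a proportion at least $\eps$ of the cubes. By overspill, this also holds for some infinite $\lambda$ smaller than the square root of the side of $Q$. Apply \textbf{Theorem \ref{thm:inverse}} on each of these cubes, adjust the phases, and take real parts. On the other cubes take zero. The resulting internal function is structured, because almost every point is at infinite distance from the boundaries of the cubes. It has positive correlation with $f^\perp$, which is impossible. This proves \eqref{eq:unif}.

By telescoping, $\limsup_\lambda|\Lambda_{\sigma,\lambda}(f)-\Lambda_{\sigma,\lambda}(\psi)|=O_{d,k}(\eps)$ for both choices of $\sigma$. By translation invariance, $\Lambda_{\sigma,\lambda}(\psi)$ is the Loeb integral over $x\in Q$ of
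\[
I_x(\sigma,\lambda):=\st\int_{[0,1]^d}\int\prod_j\psi(x+\lambda y+j\lambda s)\,d\sigma(s)\,dy .
\]
Fatou's lemma gives
\[
\limsup_i|\Lambda_{\sigma^M,\lambda_i}(\psi)-\Lambda_{\beta,\lambda_i}(\psi)|\le\frac1M\sum_{a\le M}\int_Q\limsup_i|I_x(\sigma_a,\lambda_i)-I_x(\beta,\lambda_i)|\,dx .
\]
The right side tends to zero as $M\to\infty$, by \textbf{Proposition \ref{prop:nil}} and dominated convergence. Therefore $\limsup_i\Lambda_{\beta,\lambda_i}(f)=O_{d,k}(\eps)$. This contradicts \eqref{eq:lower} for small $\eps$. \qed

\subsection{Proof of necessity: polynomial obstructions}

We extend the examples in \cite{Bo,CMP,DK}. Suppose that $\Sigma\subseteq\bigcup_{b\le q}\{P_b=1\}$, where $P_b$ is homogeneous of degree $n_b\in\{1,\dots,k-1\}$. Divide $\R/\Z$ into arcs of length $2^{-k-2}$, and partition $\R^d$ according to the arcs containing $P_1(x),\dots,P_q(x)$. One class $A$ has positive upper Banach density.

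Suppose that \eqref{eq:AP} holds. Then $P_b(s)=\lambda^{n_b}$ for some $b$, and
\[
n_b!\,\lambda^{n_b}=n_b!\,P_b(s)=\sum_{j=0}^{n_b}(-1)^{n_b-j}\binom{n_b}{j}P_b(x+js).
\]
The right side is within $1/8$ of an integer. By Weyl's equidistribution theorem, there are arbitrarily large $\lambda$ for which every number $n!\lambda^n$, $1\le n\le k-1$, has distance at least $1/4$ from $\Z$. For these $\lambda$, \eqref{eq:AP} has no solution. So the norm is not $k$-admissible. \qed

\appendix

\section{Ultraproducts}\label{app:ultra}

Fix a free ultrafilter on $\N$. An \emph{internal} object is an ultralimit of ordinary (\emph{standard}) objects. Internal functions are ultralimits of Borel functions, and \emph{bounded} means bounded by a standard constant. We write $\st$ for the standard part, and omit it when a bounded internal function is regarded as a random variable. An ultraproduct of probability spaces carries the Loeb measure. We use the following facts; see \cite{Ke}.
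\begin{enumerate}
\item A bounded Loeb measurable function agrees almost everywhere with an internal function that has the same bound.
\item On the ultraproduct of product spaces, Fubini's theorem holds for all Loeb measurable functions. In particular, the usual proof of the Hewitt--Savage law applies to the $\sigma$-algebra of \textsc{Section \ref{sec:control}}: a function invariant under the finitary permutations of an infinite set of indices almost surely does not depend on the corresponding $s_i$.
\item (Overspill.) An internal set of reals that contains arbitrarily large standard numbers contains an infinite number below any given positive infinite number.
\end{enumerate}

\section{The inverse theorem on the torus}\label{app:inverse}

\begin{theorem}\label{thm:inverse}
Let $t\in\N$ and $\eta>0$. There are $c>0$, $D\in\N$, and finitely many nilmanifolds $G/\Gamma$, each with a compact family of continuous functions, such that the following holds. If $|f|\le1$ on $\T^d$ and $\|f\|_{U^t}\ge\eta$, then
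\[
\Bigl|\int_{[0,1)^d}f(x)F(g(x)\Gamma)\,dx\Bigr|\ge c
\]
for some $F$ in one of the families and some polynomial map $g:\R^d\to G$ of degree at most $D$.
\end{theorem}

This is a known consequence of the theorem of Green, Tao, and Ziegler \cite{GTZ}; compare \cite{Ta} for $d=1$. Their theorem says that a $1$-bounded function on $\{1,\dots,N\}$ with $U^t$ norm at least $\eta$ has correlation $\gtrsim_{t,\eta}1$ with a sequence $F(a^nz\Gamma)$. Here $G/\Gamma$ comes from a finite list and $F$ has bounded Lipschitz norm, both depending only on $t$ and $\eta$. We recall the deduction.

\begin{proof}
We may assume $t\ge2$. By a partition of unity and approximation, we may also assume that $f$ is continuous and supported in a box of side at most $1/4$ inside $[0,1)^d$. The cutoff is absorbed into $F$ by adding a torus factor to the nilmanifold.

For large $M$, sample $f$ at the points $n/M$ and transfer it to $\Z$ by $\iota(n):=\sum_ln_l(2M)^{l-1}$. This map is a Freiman isomorphism on $\{0,\dots,M-1\}^d$, so the $U^t$ norm stays bounded below. Hence $f(n/M)$ correlates with $F(p(n)\Gamma)$, where $p(y):=a^{\iota(y)}z$.

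Let $\mathcal P$ be the group of polynomial maps $\R^d\to G$ adapted to the lower central series. Let $\widetilde G:=\mathcal P\rtimes\R^d$, with $\tau_yq\tau_y^{-1}=q(\cdot+y)$. This group is nilpotent. The elements $\tau_nq$ with $n\in\Z^d$ and $q(\Z^d)\subseteq\Gamma$ form a lattice $\widetilde\Gamma$. Fix $\chi\in C_c((0,1)^d)$ with integral one. Then
\[
\widetilde F(\tau_yq\widetilde\Gamma):=\chi(y-\lfloor y\rfloor)\,F(q(\lfloor y\rfloor)\Gamma)
\]
is well defined and continuous, and it ranges over a compact family as $F$ does. As $M\to\infty$, the integral of $f(x)\widetilde F(\tau_{Mx}p\,\widetilde\Gamma)$ differs from the discrete correlation by $o(1)$.
\end{proof}

\end{document}
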